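# Fukaya's conjecture on Witten deformation of Feynman graph integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fukaya predicted that Feynman integrals built from Witten's deformed Green operator converge to counts of gradient flow graphs. This is known for trees. We compute the limit for every graph and in every dimension, with generic Morse functions on the edges. The prediction needs a correction: a subgraph with loops can collapse to a point, and then contributes an explicit Mathai–Quillen integral. In Chern–Simons theory these corrections cancel, except for one local term. It follows that, at every loop order, the Axelrod–Singer integral of an acyclic flat connection is a finite count of gradient graphs weighted by holonomy, plus a term independent of the connection.

## 1. Introduction

Let $f$ be a Morse–Smale function on a closed oriented Riemannian $n$-manifold $M$. Witten [Wi] observed that Hodge theory for the measure $e^{-2\lambda f}\mathrm{vol}$ becomes Morse theory as $\lambda\to\infty$. The small eigenforms $\phi(q)$ correspond to the critical points $q$, and $d$ corresponds to the count of gradient flow lines. The analysis is due to Helffer and Sjöstrand [HS].

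Fukaya proposed to extend this correspondence to graphs. Place the kernel $K_e$ of Witten's homotopy operator on each edge of a graph $\Gamma$, place an eigenform on each leg, and integrate over the positions of the vertices. The resulting number $I_\Gamma(\lambda)$ should tend to the count $\#\mathcal M_\Gamma$ of gradient flow graphs of type $\Gamma$. For trees this is the conjecture of [F2] on $A_\infty$ structures. It was proved by Chan, Leung and Ma [CLM], and Ma [Ma] proved an $S^1$-equivariant version. Dang and Rivière [DR] gave a dynamical proof for the cup product.

Graphs with loops were considered earlier, in [F1]. There Fukaya used the same limit heuristically, and conjectured that two-loop Chern–Simons theory is computed by counting gradient graphs. The methods for trees do not apply, because the singular kernels $K_e$ must now be multiplied and not just composed. We determine the limit for all graphs.

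**Theorem 1.1** (= Theorem 2.8). *For every graph $\Gamma$, and generic Morse functions on its edges and legs,*
$$\lim_{\lambda\to\infty}I_\Gamma(\lambda)=\#\mathcal M_\Gamma+\sum_{\gamma}\int_{\mathcal M_{\Gamma/\gamma}}\omega_\gamma ,$$
*where $\gamma$ runs over the nonempty subgraphs of $\Gamma$ without bridges.*

### 1.1. The forms $\omega_\gamma$

The space $\mathcal M_{\Gamma/\gamma}$ consists of gradient graphs in which each component of $\gamma$ is collapsed to a point. We call these components *ghosts*. They come from edges of length of order $\lambda^{-1}$.

The form $\omega_\gamma$ has degree $n\,b(\gamma)-|\gamma|$, where $b(\gamma)$ is the number of loops and $|\gamma|$ the number of edges. It is a local expression in the metric and the gradients $\nabla f_e$. It is obtained from the Mathai–Quillen form of the obstruction bundle $H^1(\gamma)\otimes TM$, much as constant maps contribute in Gromov–Witten theory.

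For a single loop edge, $\omega_\gamma$ is the transgression form in the Bismut–Zhang theorem [BZ]. For a directed cycle with $n$ edges it is, up to sign, the solid angle spanned by $\nabla f_1,\dots,\nabla f_n$, normalized so that the whole space has angle $1$ (Example 2.5). Theorem 1.1 therefore gives the following.

**Corollary 1.2.** *If $|\gamma|>n\,b(\gamma)$ for every nonempty bridgeless $\gamma\subset\Gamma$, then $I_\Gamma(\lambda)\to\#\mathcal M_\Gamma$. This fails in general. For $n\ge2$, let $\Gamma$ be a directed $n$-gon with one leg, labeled by a local maximum $q$. Then*
$$\lim_{\lambda\to\infty} I_\Gamma(\lambda)=\#\mathcal M_\Gamma\pm\angle\big(\nabla f_1(q),\dots,\nabla f_n(q)\big)\notin\mathbb Z .$$

In Chern–Simons theory the sum over graphs does not depend on $\lambda$, and the ghosts other than $\Gamma$ itself cancel. This proves the conjecture of [F1], with the count completed by graphs having loop edges, and extends it to all orders.

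**Theorem 1.3** (= Theorem 2.10). *Let $A$ be an acyclic flat connection with compact structure group on a closed oriented $3$-manifold. For every $k\geq1$, its connected $(k+1)$-loop Axelrod–Singer integral satisfies*
$$Z_k^{\mathrm{CS}}(A)=Z_k^{\mathrm{Morse}}(A)+a_k .$$
*Here $Z_k^{\mathrm{Morse}}(A)$ is a finite count of trivalent gradient graphs weighted by holonomy, and $a_k$ is a local integral independent of $A$.*

**Remark 1.4.** Shimizu [S2] gave a Morse theoretic description of the two-loop term for $SU(2)$; see [CS] for the need for loop edges. For the trivial connection on a homology sphere, Watanabe [Wa] defined graph counts of all orders, and Shimizu [S1] identified them with the Kontsevich–Kuperberg–Thurston invariant. These arguments are topological and do not address the limit of $I_\Gamma(\lambda)$.

As in [Wa], we choose the functions on different edges independently. We do not treat the constrained choice $f_j-f_i$ on ribbon graphs, or the jumping vertices of [Ma].

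Section 2 defines the two sides of the formula and states the theorems. Section 3 proves Theorem 2.8. A stochastic flow describes the heat kernel, a microlocal estimate controls long edges, and resolution of singularities controls short edges. Section 4 proves Theorem 2.10.

## 2. Witten's deformation of Feynman graph integrals

We write $\mathbb R_+=(0,\infty)$. Fix $\beta\in C_c^\infty((-1,1))$ equal to $1$ on $[-\frac12,\frac12]$, and put $\beta_T(t)=\beta(t/T)$.

Forms may take values in a flat Euclidean vector bundle. In that case vertices carry flat multilinear functionals, flow lines act by parallel transport, and a critical point stands for a vector in the fiber over it. We suppress this from the notation.

### 2.1. Propagators and graph integrals

Let $\psi_t$ be the flow of $\nabla f$. For a critical point $p$, let $V_p^+$ and $V_p^-$ be the sets of points tending to $p$ as $t\to-\infty$ and as $t\to+\infty$ respectively. We orient $V_p^-$, whose dimension is the index $\deg p$; this coorients $V_p^+$. We assume that $f$ is Morse–Smale, that is, all $V_p^+$ and $V_q^-$ are transversal. Put
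$$d_f^*=d^*+2\lambda\iota_{\nabla f},\qquad \Delta_f=dd_f^*+d_f^*d,$$
and let $P$ be the spectral projector of $\Delta_f$ for $[0,1)$.

**Theorem 2.1** ([HS]; see [BZ] for coefficients). *There is $c>0$ such that, for large $\lambda$, $\operatorname{Spec}\Delta_f\subset[0,e^{-c\lambda}]\cup[c\lambda,\infty)$, and the rank of $P$ is the dimension of the Morse complex $CM_f$.*

The chain map $\Phi(\alpha)=\sum_p\big(\int_{V_p^-}\alpha\big)p$ identifies the range of $P$ with $CM_f$ for large $\lambda$; this is recovered in Lemma 3.7. We write $\phi$ for the inverse. Witten's homotopy operator is $H=d_f^*\Delta_f^{-1}(1-P)$, and it satisfies $dH+Hd=1-P$.

The kernel $k(x,y)$ of an operator acts by $\alpha\mapsto\int_yk\wedge\alpha(y)$, where $\int_y$ removes $d^ny$ from the left. Let $K$ and $K^\epsilon$ be the kernels of $H$ and $e^{-\epsilon\Delta_f}H$. They have degree $n-1$.

**Definition 2.2.** A *graph* $\Gamma$ consists of finite ordered sets of vertices $\Gamma^{[0]}$, of directed edges $E$, and of legs. An edge $e$ goes from $e^-$ to $e^+$ and carries a function $f_e$. Loop edges and multiple edges are allowed. A leg $l$ is attached to a vertex and carries a function $f_l$ and a critical point $q_l$ of $f_l$. We assume
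$$n|\Gamma^{[0]}|=(n-1)|E|+\sum_l\deg q_l .$$
Write $M^\Gamma=M^{\Gamma^{[0]}}$, and let $x_l$ be the position of the vertex of $l$. We define
$$I_\Gamma(\lambda)=\lim_{\epsilon\to0}\int_{M^\Gamma}\bigwedge_{e}K_e^\epsilon(x_{e^+},x_{e^-})\wedge\bigwedge_l\phi(q_l)(x_l).$$

We will see that the limit exists. If there are no loop edges, it is the absolutely convergent integral with $K_e$ in place of $K^\epsilon_e$.

We orient $M^\Gamma\times\mathbb R_+^E$ so that integrating $\bigwedge_e(a_e\wedge dt_e)\wedge b$ gives $\int_{M^\Gamma}\bigwedge_e(\int a_e\,dt_e)\wedge b$ when the $a_e$ have degree $n-1$.

### 2.2. Ghost forms

Let $\mathcal E$ be an oriented Euclidean bundle of rank $m$, with a metric connection of curvature $R$. Its Mathai–Quillen form [MQ] is given in an orthonormal frame by
$$U_{\mathcal E}=(4\pi)^{-m/2}e^{-|\xi|^2/4}\sum_{|I|\text{ even}}\operatorname{sgn}(I,I^c)\operatorname{Pf}(2R_I)\,(\nabla\xi)^{I^c}.$$
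It has fiber integral $1$, and restricts on the zero section to the Euler form. We write $U=U_{TM}$.

**Definition 2.3.** For $\gamma\subset E$, let $M^{\Gamma/\gamma}\subset M^\Gamma$ be defined by $x_{e^+}=x_{e^-}$ for $e\in\gamma$. Let $\nu_\gamma$ be its normal bundle, oriented as a tubular neighborhood. A point of $\nu_\gamma$ is a configuration $x$ with tangent vectors $w_v$, modulo a common translation on each component of $\gamma$. For $e\in\gamma$ define $\xi_e:\nu_\gamma\times\mathbb R_+^\gamma\to TM$ by
$$\xi_e=\frac{w_{e^-}-w_{e^+}+t_e\nabla f_e}{\sqrt{t_e}}.\tag{2.1}$$
The *ghost form* is the fiber integral
$$\omega_\gamma=\int_{w,t}\ \bigwedge_{e\in\gamma}\xi_e^*U .$$
It has degree $n\,b(\gamma)-|\gamma|$ on $M^{\Gamma/\gamma}$, and is in general only defined almost everywhere.

If $e$ is a bridge of $\gamma$, a change of $t_e$ can be compensated by translating one side of $e$. Hence $\omega_\gamma=0$ in that case. In general $\omega_\gamma$ is, up to sign, a product over the components of $\gamma$.

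For connected $\gamma$, let $\mathbb H_\gamma\to\mathbb R_+^\gamma$ be the subbundle of the trivial bundle $\mathbb R^\gamma$ with fibers $\{(\sqrt{t_e}c_e)_e: c\in H_1(\gamma;\mathbb R)\}$. We give it the induced metric and connection, and write $\Pi$ for the orthogonal projection onto it.

**Lemma 2.4.** *For connected $\gamma$ and arbitrary functions $f_e$,*
$$\int_w\bigwedge_{e\in\gamma}\xi_e^*U=\pm\,\zeta^*U_{\mathbb H_\gamma\otimes TM},\qquad \zeta=\Pi\big(\sqrt{t_e}\,\nabla f_e\big)_{e\in\gamma}.$$

The proof is in Section 3.1. For a flat line and $\zeta=0$, this is the identity of Balduf and Hu [BH] between the topological and Pfaffian forms of a graph.

**Example 2.5.** For a directed cycle, $\mathbb H_\gamma$ is a trivial line and $\zeta=\sum t_e\nabla f_e/\sqrt{\sum t_e}$. Suppose there are $n$ edges with independent gradients. Then $\zeta$ is a diffeomorphism from $\mathbb R_+^n$ onto the open cone they span. So $\pm\omega_\gamma$ is the Gaussian measure of this cone, which is its normalized solid angle. For $n\geq2$ it lies in $(0,\frac12)$.

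### 2.3. Relation with Morse flow graphs

**Definition 2.6.** Let $\mathcal M_{\Gamma/\gamma}\subset M^{\Gamma/\gamma}\times\mathbb R_+^{E\setminus\gamma}$ be defined by
$$x_{e^+}=\psi^e_{t_e}(x_{e^-})\quad(e\notin\gamma),\qquad x_l\in V^+_{q_l}.$$
Its expected dimension is $n\,b(\gamma)-|\gamma|$. Let $\delta_f$ be the current on $\mathbb R_+\times M\times M$ given in charts by $\delta(z)d^nz$, with $z=y-\psi_{-t}x$. We fix signs by setting
$$\int_{\mathcal M_{\Gamma/\gamma}}\omega_\gamma=\int_{\nu_\gamma\times\mathbb R_+^E}\bigwedge_e\kappa_e\wedge\bigwedge_l[V_{q_l}^+],\qquad
\kappa_e=\begin{cases}\xi_e^*U&e\in\gamma,\\ \delta_{f_e}(t_e,x_{e^+},x_{e^-})&e\notin\gamma.\end{cases}\tag{2.2}$$
For $\gamma=\emptyset$ this is the signed count $\#\mathcal M_\Gamma$.

The integral (2.2) is improper at the ends where flow lines break. To define it, insert the factors $\beta_T(t_e)$ for $e\notin\gamma$ and $\chi_{q_l}(\psi^l_{-T}x_l)$ for the legs, and let $T\to\infty$. Here $\chi_q$ denotes a compactly supported function on $V_q^+$ (or on $V_q^-$) equal to $1$ near $q$.

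To state the genericity condition, fix a countable family of oriented charts $O$ such that every finite subset of $M$ lies in one of them. We take each $O$ to be a finite disjoint union of balls, with coordinates extending smoothly to $M$.

For $S\subset E$ put $\mathbb A_S=(\mathbb R^n)^{\Gamma^{[0]}}\times\mathbb R^S\times(\mathbb R^n)^S$. Near $\tau=0$ in $O^{\Gamma^{[0]}}\times\mathbb R^S$ define
$$J_S(x,\tau)=(x,\tau,v)\in\mathbb A_S,\qquad v_e=\frac{x_{e^+}-\psi^e_{-\tau_e}x_{e^+}}{\tau_e},$$
$$F_S=\big(J_S,\ (x_{e^+},x_{e^-})_{e\notin S},\ (x_l)_l\big).$$
These maps are smooth, and $v_e=\nabla f_e$ at $\tau_e=0$.

**Definition 2.7.** A *test map* is a smooth map from a submanifold of a Euclidean space to $\mathbb A_S$ whose graph is semialgebraic over $\mathbb Q$. There are countably many.

The *flow maps* of an edge are $(t,x)\mapsto(x,\psi_{-t}x)$, for $t>0$, and the inclusions $V_p^+\times V_q^-\subset M\times M$. The flow maps of a leg are the inclusions $V_p^+\subset M$.

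The tuple $\vec f=(f_e,f_l)$ is *generic* if its members are Morse–Smale, and each $F_S$ is transversal to every product of a test map with flow maps.

Taking $S=\emptyset$ and a partial diagonal as test map shows that each $\mathcal M_{\Gamma/\gamma}$ is then cut out transversally.

**Theorem 2.8.** *Generic tuples form a residual set in the $C^\infty$ topology. For generic $\vec f$, the number $I_\Gamma(\lambda)$ is defined for large $\lambda$, the set $\mathcal M_\Gamma$ is finite, each integral (2.2) converges, and*
$$\lim_{\lambda\to\infty}I_\Gamma(\lambda)=\#\mathcal M_\Gamma+\sum_{\substack{\emptyset\ne\gamma\subset E\\ \gamma\text{ bridgeless}}}\int_{\mathcal M_{\Gamma/\gamma}}\omega_\gamma .$$

### 2.4. Relation with Chern–Simons theory

Let $n=3$. Let $A$ be a flat connection with compact structure group, and fix an invariant inner product on the Lie algebra $\mathfrak g$. We use the adjoint bundle as coefficients and assume that it is acyclic. Each vertex carries the functional $\langle[a,b],c\rangle$.

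Take $2k$ numbered vertices, each with three numbered slots. Let $\mathcal G_k$ be the set of ways of joining the slots by $3k$ numbered directed edges so as to obtain a connected graph. Let $\operatorname{sgn}\Gamma$ compare the two resulting orderings of the slots. For propagators $K_1,\dots,K_{3k}$ put
$$Z_k(K_1,\dots,K_{3k})=c_k\sum_{\Gamma\in\mathcal G_k}\operatorname{sgn}\Gamma\int_{M^\Gamma}\bigwedge_iK_i,\qquad c_k^{-1}=2^{3k}\,6^{2k}\,(2k)!\,(3k)!,$$
regularized as in Definition 2.2. Let $Z_k^{\mathrm{CS}}(A)$ be its value when every $K_i$ is the kernel of $d^*\Delta^{-1}$.

Up to an overall sign convention, this is the integral $I^{conn}_{k+1}$ of [AS, §3]. The prescriptions for loop edges agree. Indeed, near the diagonal the heat kernel is a scalar kernel times the identity of $\mathfrak g$, up to an error vanishing to infinite order at time $0$, and the bracket kills the scalar part.

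**Definition 2.9.** Choose $f_1,\dots,f_{3k}$ generic for every $\Gamma\in\mathcal G_k$. Choose contracting homotopies $\mathsf g_i$ of the twisted Morse complexes $CM_{f_i}$. We define
$$Z_k^{\mathrm{Morse}}(A)=c_k\sum_{\Gamma\in\mathcal G_k}\operatorname{sgn}\Gamma\sum_{C\subset E}\#_A\mathcal M_{\Gamma,C}.$$
The space $\mathcal M_{\Gamma,C}$ is defined like $\mathcal M_\Gamma$, except that each edge $i\in C$ is *cut*. For a cut edge we require $(x_{i^+},x_{i^-})\in V_p^+\times V_q^-$ for some $p,q$ with $\deg q=\deg p+1$.

The count $\#_A$ uses the current $\delta_{f_i}$ on an uncut edge, and the kernel of $\alpha\mapsto\sum_{p,q}[V_p^+](\mathsf g_i)_{pq}\int_{V_q^-}\alpha$ on a cut edge. Thus each gradient graph is weighted by a sign and a contraction of holonomies, brackets and entries of the $\mathsf g_i$.

**Theorem 2.10.** *The sets $\mathcal M_{\Gamma,C}$ are finite, and*
$$Z_k^{\mathrm{CS}}(A)=Z_k^{\mathrm{Morse}}(A)+c_k\sum_{\Gamma\in\mathcal G_k}\operatorname{sgn}\Gamma\; w_{\mathfrak g}(\Gamma)\int_M\omega_{E},$$
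*where $w_{\mathfrak g}(\Gamma)$ is the contraction of the structure constants along $\Gamma$. In particular, for two acyclic flat connections with the same structure group,*
$$Z_k^{\mathrm{CS}}(A)-Z_k^{\mathrm{CS}}(A')=Z_k^{\mathrm{Morse}}(A)-Z_k^{\mathrm{Morse}}(A').$$

## 3. Proof of Theorem 2.8

**Notations 3.1.** Put
$$h=\frac1{2\lambda},\qquad Q=hd^*+\iota_{\nabla f},\qquad L=[d,Q]=h\Delta+\mathcal L_{\nabla f}.$$
Then $H=\int_0^\infty Qe^{-tL}(1-P)\,dt$. We allow $h=0$, for which $e^{-tL}=\psi_{-t}^*$. Transposition under the wedge pairing replaces $f$ by $-f$ in $L$. Sobolev norms are written $\|\cdot\|_s$, and limits are taken along arbitrary sequences.

### 3.1. Analytic results

#### 3.1.1. Convergence of currents

Let $\Lambda\subset T^*X$ be a closed cone containing the zero section. We say $u_j\to u$ *along* $\Lambda$ if the convergence is weak and, for each $\zeta\notin\Lambda$, there is a pseudodifferential operator $A$ elliptic at $\zeta$ with $Au_j$ bounded in $C^\infty$ for large $j$.

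Locally this implies convergence in Hörmander's space $\mathcal D'_{\Lambda'}$, for every closed conic neighborhood $\Lambda'$ of $\Lambda$. We may therefore use the following rules [Hö, §8.2], [BDH].

- Tensor products converge along the product cone.
- Proper push-forwards converge along the pushed-forward cone.
- If $dF^*$ kills no nonzero covector of $\Lambda$, then $F^*u_j\to F^*u$ weakly.

For a smooth map $g$ put $N^*g=\{(g(y),\eta):dg_y^*\eta=0\}$. The condition in the last rule holds for $N^*g$ exactly when $F$ is transversal to $g$.

Let $g_*\alpha$ be the push-forward of a compactly supported smooth form on a manifold with corners. Its wave front set lies in the union of the sets $N^*(g|_Y)$ over the strata $Y$. If $F$ is transversal to all $g|_Y$, then $F^*g_*\alpha$ is given by integration over the fiber product.

#### 3.1.2. Gaussian sections

The next lemma is the Thom form version of the probabilistic Gauss–Bonnet–Chern formula of [NS].

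**Lemma 3.2.** *Let $\mathcal E$ be an oriented subbundle of a trivial Euclidean bundle, with orthogonal projection $\Pi$ and the induced connection. Let $W$ be a standard Gaussian vector. The expectation of the current of the graph of $\Xi=\sqrt2\,\Pi W$ is $U_{\mathcal E}$.*

*Proof.* In an orthonormal frame $e_a$ the current is $\delta(\xi-\Xi)\bigwedge_a(\nabla\xi^a-\nabla\Xi^a)$. At a given point, $\Xi$ depends only on $\Pi W$, while $\nabla\Xi^a=\sqrt2\langle de_a,(1-\Pi)W\rangle$. So they are independent. The Gauss equation gives $\mathbb E[\nabla\Xi^a\wedge\nabla\Xi^b]=2R_{ab}$, and Wick's formula gives the Pfaffians. ∎

Fix an isometric embedding $M\subset\mathbb R^m$.

*Proof of Lemma 2.4.* By Lemma 3.2, $\bigwedge_e\xi_e^*U$ is the expected current of $\{\xi=\Xi\}$, where $\Xi$ is the Gaussian section of $\mathbb R^\gamma\otimes TM$. For fixed $x$ and $t$, the map $w\mapsto\xi$ is an affine isomorphism onto $\{\Pi\xi=\zeta\}$. Integration over $w$ thus gives, up to sign, the expected current of $\{\Pi\Xi=\zeta\}$. Now apply Lemma 3.2 to $\mathbb H_\gamma\otimes TM\subset\mathbb R^\gamma\otimes\mathbb R^m$. ∎

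#### 3.1.3. The heat form

We treat the time parameters as form variables, as in [WW, WY]. On forms on $\mathbb R_+\times\mathbb R\times M$, with coordinates $(\sigma,\tau,x)$, put
$$\mathbb L=[d,\ \sigma^2d^*+\tau\iota_{\nabla f}],$$
where $d$ is the total differential. Let $\mathcal K(\sigma,\tau,x,y)$ be the kernel of $e^{-\mathbb L}$ applied to forms on $M$. It has degree $n$.

On the curve $\sigma=\sqrt{ht}$, $\tau=t$ we have $e^{-\mathbb L}=(1-dt\,Q)e^{-tL}$. So $\mathcal K$ restricts there to
$$\mathcal K_h=k_t+\ell_t\wedge dt,\tag{3.1}$$
where $k_t$ and $\ell_t$ are the kernels of $e^{-tL}$ and $Qe^{-tL}$.

**Lemma 3.3.** *The form $\mathcal K$ is closed. Let $O$ be a chart and $\chi\in C_c^\infty(O)$. For $y\in O$, the form $\chi(y)\mathcal K$ is the pull-back under*
$$\xi=(y-\psi_{-\tau}x)/\sigma$$
*of an $n$-form $\Theta(\sigma,\tau,x,\xi)$ that is smooth up to $\sigma=0$ and Schwartz in $\xi$. Moreover:*

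1. *$\Theta=O(\sigma^\infty)$ where $\psi_{-\tau}x\notin\operatorname{supp}\chi$;*
2. *on $\sigma=0$, the integral of $\Theta$ over $\xi$ is $\chi(\psi_{-\tau}x)$;*
3. *on $\sigma=\tau=0$, we have $\Theta=\chi(x)U$.*

*Proof.* We use the gradient Brownian flow of [ELL]. Let $X_i$ be the tangential parts of the coordinate fields of $\mathbb R^m$. They satisfy $\sum X_i\otimes X_i=g^{-1}$ and $\sum X_i\otimes\nabla X_i=0$. Hence $d^*=-\sum\iota_{X_i}\mathcal L_{X_i}$.

Since $\iota_{X_i}^2=0$, we also have $\sigma^2d^*=-\sum\iota_{\sigma X_i}\mathcal L_{\sigma X_i}$ on the total space. Therefore
$$\mathbb L=\mathcal L_{\tau\nabla f}-\sum_i\mathcal L_{\sigma X_i}^2 .$$
Let $\Psi(\sigma,\tau,x)$ be the time-one solution, starting at $x$, of
$$d\Psi_s=\sqrt2\,\sigma\sum_iX_i(\Psi_s)\circ dW^i_s-\tau\nabla f(\Psi_s)\,ds.$$
It is smooth in $(\sigma,\tau,x)$ for all real $\sigma$. Its derivatives and its inverse Jacobian have all moments, locally uniformly. Itô's formula gives $e^{-\mathbb L}\alpha=\mathbb E[\Psi^*\alpha]$; see [Ku] for these facts. So $\mathcal K$ is the expected current of the graph $y=\Psi$, and is closed. With coefficients, one inserts the parallel transport along the path.

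In coordinates, $\Xi=(\Psi-\psi_{-\tau}x)/\sigma$ is smooth across $\sigma=0$, with the same moment bounds for its ordinary and Malliavin derivatives. The equations $y=\Psi$ and $\xi=\Xi$ define the same current, so
$$\Theta=\mathbb E\Big[\chi(\Psi)\,\delta(\xi-\Xi)\bigwedge_ad(\xi^a-\Xi^a)\Big].$$
On the event $\Psi\in\operatorname{supp}\chi$, the Malliavin covariance of $\Xi$ is
$$2\int_0^1(d\Psi_1\,d\Psi_s^{-1})(d\Psi_1\,d\Psi_s^{-1})^*\,ds.$$
The factor $\sigma$ has cancelled. The inverse of this matrix therefore has all moments, uniformly down to $\sigma=0$.

For a smooth Wiener functional $Y$, integration by parts [IW, Ch. V] gives
$$\partial_\xi^a\,\mathbb E\big[\chi(\Psi)Y\delta(\xi-\Xi)\big]=\mathbb E\big[Y_a\mathbf 1_{\{\Xi>\xi\}}\big],$$
where $Y_a$ has locally bounded moments and vanishes unless $\Psi\in\operatorname{supp}\chi$. Derivatives in $(\sigma,\tau,x)$ and multiplication by $\xi$ produce expressions of the same type. This proves smoothness and Schwartz decay. It also proves (1), since the event then has probability $O(\sigma^\infty)$.

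Statement (2) is immediate from the formula for $\Theta$. At $\sigma=\tau=0$ we have $\Xi=\sqrt2\sum X_i(x)W_1^i$, so (3) is Lemma 3.2. ∎

**Lemma 3.4.** *As $h\to0$, $\mathcal K_h\to\delta_f$ on $\mathbb R_+\times M\times M$ along the conormal bundle of $\{y=\psi_{-t}x\}$. For bounded $t$ and $0\le h\le1$ we have $e^{-tL}=\psi_{-t}^*R_{t,h}$, where the $R_{t,h}$ form a bounded family of pseudodifferential operators of order $0$. Moreover $R_{t,h}\to1$ on $C^\infty$.*

*Proof.* Use the coordinates $t$, $x$ and $z=y-\psi_{-t}x$. The coefficients of $\mathcal K_h$ have the form $\sigma^{-n}a(\sigma,t,x,z/\sigma)$, with $a$ smooth and Schwartz in the last variable. All their derivatives in $(t,x)$ are locally bounded in $L^1$. Only the coefficient of $d^nz$ survives in the limit, and Lemma 3.3(2) identifies it.

The symbol of $R_{t,h}$ has the form $\hat a(\sigma,t,x,\sigma\eta)$, which is bounded in $S^0_{1,0}$. ∎

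### 3.2. A priori estimate for long edges

We follow the dynamical viewpoint of [HL, DR], with anisotropic norms as in [FRS, DZ]. In addition to the convergence of projectors proved in [DR], we need uniform wave front bounds on kernels.

Let $\hat\psi_t$ be the cotangent lift of the flow. Let $\mathcal N^\pm\subset T^*M$ be the union of the conormal bundles of the $V_p^\pm$. The first lemma is a standard argument for linear flows without bounded orbits [Se].

**Lemma 3.5.** *The cones $\mathcal N^\pm$ are closed and meet only in the zero section. If $t_j\to\infty$ and $(\xi_j,\hat\psi_{-t_j}\xi_j)$ converges, its limit lies in $\mathcal N^+\times\mathcal N^-$.*

*Proof.* By hyperbolicity of the critical points, $\mathcal N^+$ consists of the covectors with bounded backward orbit, and $\mathcal N^-$ of those with bounded forward orbit. These half-orbits tend to zero. The Morse–Smale condition says that no nonzero full orbit is bounded.

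It follows that
$$|\hat\psi_s\xi|\le C(|\xi|+|\hat\psi_t\xi|)\qquad(0\le s\le t).$$
Otherwise, normalize a sequence of counterexamples at the time where the norm is largest. That time moves away from both ends, so a limit is a nonzero bounded orbit. The last assertion follows from this inequality, and closedness follows by letting $t\to\infty$ in it. ∎

Let $C_\delta$ be the cone of covectors at angle at least $\delta$ from $\mathcal N^+$, measured in the cosphere bundle. Take $\delta$ so small that $\mathcal N^-\setminus0\subset C_{4\delta}$.

We work on $X=M$ or $X=M\times M$, with $e^{-tL}$ acting on the first factor. Put $\mathcal C_\delta=C_\delta$ in the first case, and
$$\mathcal C_\delta=\{(\xi,\eta):\xi\in C_\delta,\ |\xi|\ge\delta|\eta|\}$$
in the second. Let $A$ be a scalar operator of order $0$, with principal symbol in $[0,1]$, microsupported in $\mathcal C_\delta$ and microlocally equal to $1$ on $\mathcal C_{2\delta}$.

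By Lemma 3.5 and compactness, there is $T_1$ such that for $t\ge T_1$
$$\hat\psi_{-t}C_\delta\subset C_{3\delta},\qquad |\hat\psi_{-t}\xi|\ge\tfrac4\delta|\xi|\ \text{ on }C_\delta,\qquad|\hat\psi_t\xi|\ge2|\xi|\ \text{ off }C_{3\delta}.\tag{3.2}$$
In both cases $\hat\psi_{-t}$ then maps $\mathcal C_\delta$ into $\mathcal C_{3\delta}$ and at least doubles lengths.

**Lemma 3.6.** *For large $s$ and any $N$, uniformly in $t\in[T_1,2T_1]$ and $h\in[0,1]$,*
$$\|Ae^{-tL}u\|_s\le\tfrac18\|Au\|_s+C\|u\|_{-N}.\tag{3.3}$$
*For $X=M$, the norm $\|u\|_{\mathcal H}=\|Au\|_s+\|u\|_{-s}$ satisfies*
$$\|e^{-tL}u\|_{\mathcal H}\le\tfrac14\|u\|_{\mathcal H}+C\|u\|_{-s-1}.\tag{3.4}$$

*Proof.* Let $D=(1+\Delta_X)^{1/2}$, and write $e^{-tL}=\psi_{-t}^*R$ as in Lemma 3.4. On $M\times M$, we only compose $R$ with operators microsupported where $|\xi|\ge c|\eta|$. There its symbol is a symbol in all variables, so the usual calculus applies (cf. [Hö, Theorem 18.1.35]).

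By (3.2), $Ae^{-tL}(1-A)$ is uniformly smoothing. Also
$$D^sAe^{-tL}D^{-s}=\psi_{-t}^*B,$$
where $B$ ranges over a bounded family of order $0$. Its principal symbol is at most $C_02^{-s}$, with $C_0$ independent of $s$, $t$ and $h$. The sharp Gårding inequality gives
$$\|Bw\|_0\le2C_02^{-s}\|w\|_0+C\|w\|_{-N-s}.$$
Taking $w=D^sAu$ and $s$ large proves (3.3).

Apply the same argument to $D^{-s}e^{-tL}(1-A)D^s$, using the last inequality of (3.2). It gives
$$\|e^{-tL}(1-A)u\|_{-s}\le\tfrac18\|u\|_{-s}+C\|u\|_{-s-1}.$$
By interpolation, $\|e^{-tL}Au\|_{-s}\le C\|Au\|_{-s}\le\frac18\|Au\|_s+C\|u\|_{-s-1}$. Adding the three estimates proves (3.4). ∎

**Lemma 3.7.**

1. *As $T\to\infty$, $\psi_{-T}^*(\chi_q[V_q^+])$ converges along $\mathcal N^+$ to a current, which we denote by $[V_q^+]$. As $h\to0$, $\phi(q)\to[V_q^+]$ along $\mathcal N^+$.*
2. *The kernel of $\alpha\mapsto\phi(p)\int_{V_q^-}P\alpha$ converges along $\mathcal N^+\times\mathcal N^-$ to the kernel of $\alpha\mapsto[V_p^+]\int_{V_q^-}\alpha$. In particular $P$ has a limit $P_0$.*
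3. *Let $y_t$ be the kernel of $e^{-tL}(1-P)$. For some $N$ and $c>0$, $\|y_t\|_{-N}\le Ce^{-ct}$ uniformly for small $h\ge0$. For each $s$ there are $c_s,h_s>0$ such that $\|Ay_t\|_s\le C_se^{-c_st}$ for $t\ge T_1$ and $0\le h\le h_s$.*

*Proof.* Let $\mathcal H$ be the completion of the smooth forms for $\|\cdot\|_{\mathcal H}$, with $s$ large. It embeds compactly in $H^{-s-1}$. Put $S_h=e^{-T_1L}$.

*Resolvents.* For $|z|\ge\frac12$, (3.4) gives
$$\|u\|_{\mathcal H}\le4\|(z-S_h)u\|_{\mathcal H}+C\|u\|_{-s-1}.\tag{3.5}$$
So $z-S_0$ is semi-Fredholm there. It is invertible for large $z$, hence its spectrum in this region is discrete. For $h>0$ the operator $S_h$ is smoothing, and its spectrum is described by Theorem 2.1.

On a compact subset of $\{|z|\geq\frac12\}$ free of spectrum of $S_0$, the resolvents $(z-S_h)^{-1}$ are uniformly bounded for small $h$. Otherwise there are unit vectors $u_j$ with $(z_j-S_{h_j})u_j\to0$. By (3.5) they have a nonzero weak limit point. By Lemma 3.4 for $-f$, this limit is an eigenvector of $S_0$, a contradiction. The same passage to the limit shows that the resolvents converge weakly.

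Hence the Riesz projectors converge weakly. By Theorem 2.1 there is $\rho<1$ such that $S_0$ has no spectrum in $|z|\ge\rho$ other than $1$. Moreover $P$ is uniformly bounded on $\mathcal H$, and converges weakly to the Riesz projector $P_0$ of $S_0$ at $1$. Integration over $|z|=\rho$, together with (3.4), gives
$$\|e^{-tL}(1-P)\|_{\mathcal H\to\mathcal H}\le Ce^{-ct}\qquad(t\ge T_1,\ h\ge0\text{ small}).\tag{3.6}$$

*The projector $P_0$.* The current $u_p=\chi_p[V_p^+]$ lies in $\mathcal H$. The functional $\mu_q(u)=\int_{V_q^-}\chi_qu$ is continuous on $\mathcal H$, because $A=1$ near $\mathcal N^-$.

For $p,q$ of the same index, $V_p^+\cap V_q^-$ is empty unless $p=q$. So for $t\ge0$ we have $\mu_q(\psi_{-t}^*u_p)=\delta_{pq}$, and also $\iota_{\nabla f}\psi_{-t}^*u_p=0$. Summing the Neumann series and continuing analytically gives
$$\mu_q(P_0u_p)=\delta_{pq},\qquad\iota_{\nabla f}P_0u_p=0.$$
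Since $\operatorname{rank}P_0\le\operatorname{rank}P$, the $P_0u_p$ form a basis of the range of $P_0$. Thus $\iota_{\nabla f}P_0=0$. As $P_0$ commutes with $d$, we get $\mathcal L_{\nabla f}P_0=0$.

Now (3.6) shows that $\psi_{-t}^*\to P_0$. Hence $P_0u_p=[V_p^+]$ and
$$P_0\alpha=\sum_p[V_p^+]\int_{V_p^-}\alpha.$$
In particular $\Phi$ extends continuously to $\mathcal H$.

*Proof of (1) and (2).* Choose smooth forms $\alpha_q$ with $\Phi(\alpha_q)=q$. Then $\Phi(P\alpha_q)\to q$. So $\Phi$ is invertible on the range of $P$, and the $\phi(q)$ differ from the $P\alpha_q$ by a matrix tending to $1$. Since $\delta$ and $s$ are arbitrary, the bounds in $\mathcal H$ prove (1).

Next choose smooth test forms $\alpha_q'$ dual to the currents $[V_q^+]$. The functionals $\alpha\mapsto\int_{V_q^-}P\alpha$ differ from $\alpha\mapsto\int P\alpha\wedge\alpha_q'$ by a matrix tending to $1$. The latter are represented by the projections of the $\alpha'_q$ for $-f$, which converge along $\mathcal N^-$. This proves (2).

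*Proof of (3).* The first bound follows from (3.6) and Lemma 3.4. The cone $\mathcal C_\delta$ misses $\mathcal N^+\times\mathcal N^-$. By (3.2) it also misses the conormal bundle of $\{y=\psi_{-t}x\}$ for $t\ge T_1$. So Lemma 3.4 and (2) bound $\|Ay_t\|_s$ for $t\in[T_1,2T_1]$. Finally (3.3) gives
$$\|Ay_{t+T_1}\|_s\le\tfrac18\|Ay_t\|_s+Ce^{-ct},$$
and we iterate. ∎

Fix $t_0>0$ and split the propagator as
$$K=\int_0^\infty\beta_{t_0}(t)\,\ell_t\,dt+B_h.\tag{3.7}$$
The form $B_h$ is smooth for $h>0$. Put $B^T=\int_t(\beta_T-\beta_{t_0})\delta_f$.

Let $\Lambda_f$ be the union of $\mathcal N^+\times\mathcal N^-$ and the conormal set of the map $(t,x)\mapsto(x,\psi_{-t}x)$ over $t\ge t_0/2$. It is closed by Lemma 3.5, and is contained in the union of the conormal sets of the flow maps.

**Lemma 3.8.** *There is a current $B_0$ such that $B_h\to B_0$ as $h\to0$ and $B^T\to B_0$ as $T\to\infty$, both along $\Lambda_f$.*

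*Proof.* For any $T$, $B_h$ is the kernel of
$$\int(\beta_T-\beta_{t_0})Qe^{-tL}dt-\int\beta_TQe^{-tL}P\,dt+\int(1-\beta_T)Qe^{-tL}(1-P)\,dt.$$
The first term tends to $B^T$ along $\Lambda_f$, by Lemma 3.4. The second is a linear combination of the operators in Lemma 3.7(2). Its coefficients tend to zero, because $\iota_{\nabla f}P_0=0$.

By Lemma 3.7(3) and dominated convergence, the third term converges weakly to its value at $h=0$. That value tends to zero as $T\to\infty$.

Finally let $(\xi,\eta)\notin\mathcal N^+\times\mathcal N^-$. After transposing if necessary, we may assume $\xi\notin\mathcal N^+$. Then $A$ is elliptic at $(\xi,\eta)$ for small $\delta$. For $T\geq2T_1$, Lemma 3.7(3) bounds the third term there in every Sobolev norm, uniformly in $T$ and in small $h\ge0$. For each norm, the finitely many remaining terms of a sequence $h_j\to0$ are smooth. ∎

### 3.3. Collapse of short edges

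We regard the vectors $v_e$ as free variables, which makes the problem algebraic. Fix $S\subset E$. Let $\mathbb W=\mathbb A_S\times\mathbb R^S\times(\mathbb R^n)^S$, with coordinates $(x,\tau,v,\sigma,\xi)$. Consider the graph
$$G_h=\big\{\tau_e>0,\quad\sigma_e=\sqrt{h\tau_e},\quad\sigma_e\xi_e=x_{e^-}-x_{e^+}+\tau_ev_e\quad(e\in S)\big\}.$$

For $\gamma\subset S$ write $x=\bar x+w$, where $\bar x$ is constant on each component of $\gamma$ and $w$ vanishes at one chosen vertex of each component. Isolated vertices count as components. Let $G^\gamma$ be the chain with parameters $\bar x$, $w$, $t\in\mathbb R_+^S$, $(v_e)_{e\in\gamma}$ and $(\xi_e)_{e\in S\setminus\gamma}$, given by $x=\bar x$, $\sigma=0$ and
$$\begin{aligned}
&\tau_e=0,&&\xi_e=(w_{e^-}-w_{e^+}+t_ev_e)/\sqrt{t_e}&&(e\in\gamma),\\
&\tau_e=t_e,&&v_e=(\bar x_{e^+}-\bar x_{e^-})/t_e&&(e\in S\setminus\gamma).
\end{aligned}\tag{3.8}$$
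We orient $G^\gamma$ through the deformation from $G_h$ described in Step 2 below.

Let $\Theta$ be a smooth form on $\mathbb W$, compactly supported in $(x,\tau,v)$ and Schwartz in $\xi$. For a chain $G$, write $G\cdot\Theta$ for the push-forward of $\Theta|_G$ to $\mathbb A_S$.

**Lemma 3.9.** *There is a closed cone $\Lambda_S$, contained in a finite union of conormal sets of test maps, such that*
$$G_h\cdot\Theta\to\sum_{\gamma\subset S}G^\gamma\cdot\Theta\quad\text{along }\Lambda_S,$$
*and each summand has wave front set in $\Lambda_S$.*

*Let $J:Z\to\mathbb A_S$ be transversal to all test maps. Over compact subsets of $Z$, the currents $J^*(G^\gamma\cdot\Theta)$, and $J^*(G_h\cdot\Theta)$ for small $h$, are given by absolutely convergent integrals over the fiber products.*

*Proof.* **Step 1: existence of the limit.** We bound wave front sets by resolution of singularities, in the spirit of [AD]. Compactify each $\xi_e$ in $\mathbb{RP}^n$; the form $\Theta$ extends smoothly by zero. Put $h=r^2$ and $\tau_e=s_e^2$. Then $G_h$ is parametrized by a rational map in $(r,s,x,v)$.

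By Hironaka's theorem [Hi], there is a smooth projective modification of this affine space, defined over $\mathbb Q$, with three properties. It is an isomorphism over $r\prod s_e\ne0$, the rational map becomes a morphism, and $r\prod s_e$ defines a simple normal crossing divisor.

Cut its real locus along the divisor, and keep the part where $r$ and the $s_e$ are positive. This gives a manifold with corners $Y$ and a map $g:Y\to\mathbb A_S$ such that $(r,g)$ is proper. The level set $Y_r$ parametrizes $G_h$.

Near a point with $r=0$ there are coordinates $(y',y'')\in[0,\infty)^a\times\mathbb R^b$ in which $r$ is a monomial in $y'$. Thus $Y_r$ is the product of a monomial level set with $\mathbb R^b$. These level sets have locally bounded volume, and converge as currents to the sum of the faces on which $r$ vanishes. Hence $G_h$ converges, with locally bounded mass, to the image $G_0$ of these faces.

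Let $\Lambda_S$ be the union of the zero section and the sets $N^*(g|_{Y'})$, over the strata $Y'\subset\{r=0\}$. Suppose $(p,\eta)\notin\Lambda_S$. At each point of $g^{-1}(p)\cap\{r=0\}$ we then have $d_{y''}\langle\eta,g\rangle\ne0$, and this persists nearby. So $\Lambda_S$ is closed. Integration by parts in $y''$, which is tangent to every $Y_r$, gives rapid decay of the localized Fourier transform near $\eta$, uniformly for small $r$. The same argument applies to each face separately.

**Step 2: identification of the limit.** On each open face, every $\tau_e$ is either positive or identically zero. So $G_0$ is the sum of its parts over the sets
$$\Sigma_\gamma=\{\tau_e=0\text{ exactly for }e\in\gamma\},$$
and each part is a sum of faces. We show that, for finite $\xi$, the part over $\Sigma_\gamma$ is $G^\gamma$.

First let $\gamma=S$. The chain $G_h$ is the image of $G_1$ under the scaling $(w,\tau,\sigma)\mapsto h(w,\tau,\sigma)$. Let $\pi$ be the projection to $(\bar x,v,\xi)$, and let $\alpha$ be a compactly supported form in these variables. For any $\delta>0$,
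$$\int_{G_h}\beta(|\tau|/\delta)\,\pi^*\alpha=\int_{G_1}\beta(h|\tau|/\delta)\,\pi^*\alpha\ \longrightarrow\ \int_{G_1}\pi^*\alpha.$$
The last integral converges absolutely by the area formula, since the fibers of a semialgebraic map have a bounded number of isolated points [BCR]. The left side tends to the corresponding integral over $G_0$.

Now let $\delta\to0$. The part of $G_0$ over $\tau=0$ lies in $\{w=\tau=\sigma=0\}$, and we have computed its pairing with every $\alpha$. It therefore equals $\pi_*G_1=G^S$.

For general $\gamma$, work where $\tau_e>0$ for $e\in S\setminus\gamma$. There $G_h$ is a graph over the product of the corresponding chain for $\gamma$ with the space of $(\tau_e,\xi_e)_{e\in S\setminus\gamma}$. It is given by
$$\sigma_e=\sqrt{h\tau_e},\qquad v_e=(\sigma_e\xi_e+x_{e^+}-x_{e^-})/\tau_e.$$
These functions converge smoothly as $h\to0$. Combining this with the previous case gives (3.8).

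**Step 3: pull-back.** The map $J$ is transversal to the strata of $\{r=0\}$. By the local product structure, it is also transversal to the strata of $Y_r$ for small $r$. So the pull-backs are integrals of smooth forms over manifolds with corners. This settles the case of $G_h$.

For $G^\gamma$ we must compare the parametrization by faces with (3.8). Both are semialgebraic over $\mathbb Q$ and define the same chain. Outside a subset of $\mathbb W$ of smaller dimension, both are therefore finite trivial coverings of finitely many semialgebraic cells, with the same signed degrees [BCR].

By transversality, the preimage of the exceptional subset under $J\times\mathrm{id}$ again has smaller dimension, and does not contribute. The preimage of each cell has locally finite volume in the compactified space, because $J$ is transversal to a resolution of its Zariski closure. So the two integrals converge absolutely and agree. ∎

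### 3.4. Computation of the limit

#### 3.4.1. Genericity

There are countably many transversality conditions. We apply parametric transversality on compact pieces. It suffices to show that variations $u$ of one function $f$ move $v_e$ in every direction, and move each flow map in every normal direction.

For $v_e$ at $\tau_e=0$ this is clear. For $\tau\ne0$, the variation of $\psi_{-\tau}x$ paired with $\hat\psi_{-\tau}\xi$ is
$$-\int_{-\tau}^0\langle\hat\psi_t\xi,\nabla u\rangle\,dt.$$
Suppose this vanishes for all $u$. If $x$ is critical, then $\hat\psi_t$ is positive definite, so $\xi=0$. Otherwise $u=f$ gives $\xi(\nabla f)=0$, so $\hat\psi_t\xi$ is conormal to the flow line. Take $u$ supported near an interior point of the line, vanishing on the line, with prescribed normal derivative. This gives $\xi=0$.

For $(\xi,\eta)$ conormal to $V_p^+\times V_q^-$ at $(x,y)$, the variation is
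$$\int_{-\infty}^0\langle\hat\psi_t\xi,\nabla u\rangle\,dt-\int_0^\infty\langle\hat\psi_t\eta,\nabla u\rangle\,dt.$$
If $x\ne p$, use the same kind of $u$ at a point of the backward orbit of $x$ that is not on the forward orbit of $y$. This gives $\xi=0$. Similarly $\eta=0$ if $y\ne q$.

The remaining terms pair $\nabla u(p)$ and $\nabla u(q)$ with the inverse Hessians applied to $\xi$ and $\eta$. They cannot cancel: either $p\ne q$, or $\xi$ and $\eta$ lie in complementary spectral subspaces of the Hessian.

This argument also covers the legs and the Morse–Smale condition. So generic tuples are residual.

#### 3.4.2. Finiteness

Take a sequence in $\mathcal M_\Gamma$. Pass to a subsequence along which $x$ converges and each $t_e$ converges in $[0,\infty]$. Let $S$ be the set of edges with $t_e\to0$. There are three possible degenerations.

- If $t_e\to\infty$, the ends of $e$ converge to a point of $V_p^+\times V_q^-$ with $\deg p\ge\deg q$. This has dimension at most $n$, while the flow map has a domain of dimension $n+1$.
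- If a leg breaks, $x_l$ converges to a point of some $V_p^+$ of smaller dimension.
- If $S\neq\emptyset$, then $J_S(x,t)$ converges to the frontier of the semialgebraic set $\{\tau_e>0,\ x_{e^+}-x_{e^-}=\tau_ev_e\}$. The frontier has smaller dimension than the set.

Any degeneration would give a point in a transversal fiber product of negative dimension. So $\mathcal M_\Gamma$ is compact. It has dimension zero, hence is finite.

#### 3.4.3. The limit

Choose a finite partition of unity $\{\varrho\}$ on $M^\Gamma$, subordinate to the sets $O^{\Gamma^{[0]}}$. For each $\varrho$ take $\chi\in C_c^\infty(O)$ equal to $1$ near all vertex positions in $\operatorname{supp}\varrho$. Take $t_0$ so small that flow lines of duration $t_0$ from these positions stay where $\chi=1$.

Insert (3.7) on every edge and use (3.1). Then $I_\Gamma(\lambda)$ is the sum, over $\varrho$ and $S\subset E$, of
$$\int_{M^\Gamma\times\mathbb R_+^S}\varrho\ \bigwedge_{e\in S}\beta_{t_0}\mathcal K_{e,h}\wedge\bigwedge_{e\notin S}B_{e,h}\wedge\bigwedge_l\phi(q_l).\tag{3.9}$$
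Here and below, the factors are understood to stay in their original order.

Put $\Theta=\varrho\bigwedge_{e\in S}\beta_{t_0}(\tau_e)\Theta_e$, with $\Theta_e$ from Lemma 3.3. Multiply it by a cutoff in $v$ equal to $1$ on the relevant range of $J_S$. Then (3.9) equals
$$\int F_S^*\Big((G_h\cdot\Theta)\boxtimes\mathop{\boxtimes}_{e\notin S}B_{e,h}\boxtimes\mathop{\boxtimes}_l\phi(q_l)\Big).\tag{3.10}$$

By Lemma 3.9, (3.9) converges absolutely for small $h$. The regularization in Definition 2.2 only restricts it to $t_e\ge\epsilon/h$, and changes $B_{e,h}$ by a smooth form tending to zero. So the limit $\epsilon\to0$ exists. In the absence of loop edges, Fubini's theorem identifies it with the unregularized integral.

By Lemmas 3.7, 3.8 and 3.9, the tensor product in (3.10) converges along
$$\Lambda_S\times\prod_{e\notin S}\Lambda_{f_e}\times\prod_l\mathcal N^+_{f_l}.$$
By genericity, $dF_S^*$ kills no nonzero covector in this cone. Hence (3.10) tends to
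$$\sum_{\gamma\subset S}\ \lim_{T\to\infty}\int F_S^*\Big((G^\gamma\cdot\Theta)\boxtimes\mathop{\boxtimes}_{e\notin S}B_e^T\boxtimes\mathop{\boxtimes}_l\psi_{-T}^*(\chi_{q_l}[V_{q_l}^+])\Big),$$
and each of these limits exists separately.

For finite $T$, the integral is an absolutely convergent integral over a fiber product. To see this, apply Lemma 3.9 with $Z$ the manifold cut out by the edges outside $S$ and the legs. We read off the integrand from (3.8).

- For $e\in\gamma$ we have $\sigma_e=\tau_e=0$ and $v_e=\nabla f_e$. By Lemma 3.3(3) the edge contributes $\xi_e^*U$, with $\xi_e$ as in (2.1).
- For $e\in S\setminus\gamma$ the variable $\xi_e$ is free. By Lemma 3.3(2), integrating it out leaves $\beta_{t_0}\delta_{f_e}$.
- For $e\notin S$ the edge contributes $(\beta_T-\beta_{t_0})\delta_{f_e}$.

The scaling in Step 2 of Lemma 3.9 preserves orientations, so the signs are those of (2.2). Summing over $\varrho$ and over $S\supset\gamma$ puts the cutoff $\beta_T$ on every edge outside $\gamma$. The result is the truncated integral of Definition 2.6. Terms in which $\gamma$ has a bridge vanish, and Theorem 2.8 follows. ∎

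## 4. Proof of Theorem 2.10

### 4.1. Independence of the deformation

Call a closed $3$-form $\mathcal K$ on $[0,1]\times\mathbb R_+\times M\times M$, with coordinates $(u,\sigma,x,y)$, *admissible* if it satisfies two conditions:

- it decays exponentially in $C^\infty$ as $\sigma\to\infty$;
- in charts it has the form $\Theta(u,\sigma,x,(y-x)/\sigma)$, where $\Theta$ is smooth, Schwartz in $\xi$, and restricts to $U\otimes\mathrm{id}$ on $\sigma=0$.

Integration over $\sigma$ at fixed $u$ gives a propagator $K(u)$.

**Lemma 4.1.** *For admissible $\mathcal K_1,\dots,\mathcal K_{3k}$, the number $Z_k(K_1(u),\dots,K_{3k}(u))$ is the same at $u=0$ and $u=1$.*

*Proof.* Apply Stokes' theorem to $\bigwedge_e\mathcal K_e$ on the region $\min_e\sigma_e\ge r$. For each graph, the difference between $u=1$ and $u=0$ is, up to sign, the limit as $r\to0$ of the integral over $\min\sigma_e=r$.

We compute this limit as in Lemma 3.9; only weak convergence is needed. Split each edge with $\beta(\sigma_e)$, and integrate out the parts supported at $\sigma_e\ge\frac12$, which give smooth forms. For the set $S$ of remaining edges, the relevant chain is
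$$\{\min_S\sigma_e=r,\quad\sigma_e\xi_e=x_{e^-}-x_{e^+}\}.$$
Its pieces are parametrized rationally by $\sigma_{e_0}=r$ and $\sigma_e=r+s_e$ for $e\neq e_0$. So Step 1 applies, with the divisor enlarged by the $\sigma_e$. The chain is obtained from the one with $r=1$ by scaling $(w,\sigma)$, so Step 2 applies as well.

The limit is thus a sum over nonempty $\gamma\subset E$ of absolutely convergent integrals over
$$[0,1]\times\nu_\gamma\times\{\min_\gamma\sigma_e=1\}\times\mathbb R_+^{E\setminus\gamma}.$$
An edge of $\gamma$ carries $\xi_e^*U$, with $\xi_e=(w_{e^-}-w_{e^+})/\sigma_e$. The other edges carry $\mathcal K_e$. By Lemma 2.4 with $\zeta=0$, the integral over $w$ is the product of the Euler forms of $\mathbb H_{\gamma'}\otimes TM$ over the components $\gamma'$ of $\gamma$.

We claim that such an Euler form vanishes if $b=b(\gamma')>0$. In flat space this is the vanishing found in [WW, BH]. For odd $b$ the bundle has odd rank, so the claim is clear. For even $b$, the Pfaffian on $\mathfrak{so}(b)\times\mathfrak{so}(3)$ restricts on a maximal torus to
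$$\pm\prod_{j=1}^{b/2}y_j(y_j^2-x^2).$$
It is therefore $\operatorname{Pf}(R_{\mathbb H})$ times a polynomial without constant term in $\operatorname{tr}R_{TM}^2$ and the $\operatorname{tr}R_{\mathbb H}^{2j}$.

The form $\operatorname{tr}R_{TM}^2$ has degree $4$ on $M$, so it vanishes. For the other traces, put $\theta=\operatorname{diag}(d\sigma_e/\sigma_e)$. Since $\theta\wedge\theta=0$,
$$R_{\mathbb H}=\Pi\theta(1-\Pi)\theta\Pi=-(\Pi\theta\Pi)^2.$$
An even power of a matrix of $1$-forms has trace zero. This proves the claim.

If $\gamma$ is a forest, the integral over $w$ is $\pm1$. The integrand then contains no $d\sigma_e$ with $e\in\gamma$, so the term vanishes unless $|\gamma|=1$.

In each remaining term, one edge joining two distinct vertices is contracted with the identity tensor. Cyclically permute three of the four adjacent edge ends. This preserves $\operatorname{sgn}\Gamma$ and the contracted graph. The three resulting terms sum to zero by the Jacobi identity. ∎

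Fix a large $\lambda$, and restrict the heat form of $f_i$ to $\tau=2u\lambda\sigma^2$. There $\mathbb L$ equals $\sigma^2$ times the Witten Laplacian with parameter $u\lambda$, plus nilpotent terms in $d\sigma$ and $du$. By acyclicity these Laplacians are uniformly invertible for $u\in[0,1]$. So the form decays exponentially as $\sigma\to\infty$.

The variable $(y-x)/\sigma$ differs from the variable $\xi$ of Lemma 3.3 by a smooth multiple of $\sigma$. Hence the form is admissible. By Lemma 4.1, we may compute $Z_k^{\mathrm{CS}}(A)$ with the kernels of $d_{f_i}^*\Delta_{f_i}^{-1}$.

Now put
$$H_i'=H_i+\phi\,\mathsf g_i\,\Phi P.$$
Both $H_i'$ and $d_{f_i}^*\Delta_{f_i}^{-1}$ are contracting homotopies, and their difference has a smooth kernel. This kernel is closed. It is exact, because the coefficient system on $M\times M$ is acyclic. Write it as $d\eta_i$.

Take the form above at parameter $\lambda$, regarded as constant in a new variable $u$, and add $\pm d(u\,\eta_i\wedge d\beta(\sigma))$. The result is admissible and joins the two propagators. By Lemma 4.1 again,
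$$Z_k^{\mathrm{CS}}(A)=Z_k(K_1',\dots,K_{3k}')\quad\text{for all large }\lambda,\tag{4.1}$$
where $K_i'$ is the kernel of $H_i'$.

### 4.2. Cancellation of ghosts

Expand (4.1) according to the set $C$ of edges carrying $\phi\,\mathsf g_i\Phi P$. By Lemma 3.7(2), these kernels are smooth and converge along $\mathcal N^+\times\mathcal N^-\subset\Lambda_{f_i}$ to the kernels of cut edges. So the arguments of Section 3.4 apply, with these kernels in place of $B_{e,h}$.

We conclude that the sets $\mathcal M_{\Gamma,C}$ are finite. Moreover, the limit of (4.1) is $Z_k^{\mathrm{Morse}}(A)$ plus ghost terms, indexed by triples $(\Gamma,C,\gamma)$ with $\gamma\subset E\setminus C$ nonempty and bridgeless. The edges of $\gamma$ carry the identity tensor.

If $\gamma$ contains a loop edge, its term vanishes by antisymmetry of the bracket.

Suppose $\gamma$ has no loop edge and $\gamma\ne E$. Since $\Gamma$ is connected and trivalent and $\gamma$ has no bridge, some vertex has valency exactly two in $\gamma$. Let $v$ be the first such vertex. Its two edges form a path from a vertex $a$ through $v$ to a vertex $b$.

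We use Kontsevich's involution [Ko]. Exchange the two edges, keeping the direction of each relative to the path. This is an even permutation of slots, and leaves the Lie algebra factor unchanged. The reflection
$$w_v\mapsto w_a+w_b-w_v$$
exchanges $w_a-w_v$ with $w_v-w_b$. It therefore carries the integrand of (2.2) for one graph to the integrand for the other. It reverses the orientation of $\nu_\gamma$, because $n=3$. So these terms cancel in pairs.

Only $\gamma=E$ and $C=\emptyset$ remain. In that case $\mathcal M_{\Gamma/E}=M$, and the Lie algebra factor is $w_{\mathfrak g}(\Gamma)$. This is the local term in Theorem 2.10, and the proof is complete. ∎
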